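\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\A{\mathcal A}\def\K{\mathcal K}\def\C{\mathcal C}\def\H{\mathcal H}
\def\Xh{\widehat X}\def\Xb{\overline X}\def\e{\varepsilon}

\title[Stability spaces of framed surfaces]{Stability spaces of framed surfaces: the Kontsevich--Zorich conjecture in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a framed surface. The stratum of abelian differentials marked by $\Sigma$ is a union of components of the space of stability conditions on the topological Fukaya category of $\Sigma$. Such components were expected to be contractible, which is now known to be false. We prove that in large genus and low degrees the only obstruction is symmetry: after removing the differentials that admit an involution $\omega\mapsto-\omega$, the marked stratum is $k$-connected for all $g\ge g_k$, whatever the orders of the zeros. So the Kontsevich--Zorich conjecture holds in a stable range for strata such as $\H(2g-3,1)$. For the minimal strata it fails in a fixed degree: the first non-zero higher homotopy group is $\pi_4$ or $\pi_8$, according to the spin parity, and it is detected by Prym loci.
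\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper studies the low-degree homotopy groups of the stability spaces of framed surfaces of large genus, that is, of the strata of abelian differentials. No restriction is placed on the orders of the zeros.

\subsection*{Stability spaces and strata}
Ikeda--Qiu--Zhou \cite{IQZ} realize spherical objects and spherical twists on a graded surface by arcs and braids. Their model serves the program of \cite{BS,HKK,KQ}, which describes spaces of stability conditions by differentials in order to understand their topology. The guiding expectation has been that each component is contractible.

Take a surface $\Sigma$ of genus $g$ graded by a framing, and let its topological Fukaya category be wrapped at all $n$ boundary circles. By \cite[Theorem~5.3]{HKK}, a union of components of its stability space is the space $X(\Sigma)$ of translation surfaces marked by $\Sigma$. The quotient $P(\Sigma)=X(\Sigma)/\CC$ is the part of a projectivized stratum, lifted to the Teichm\"uller space $\mathcal T_{g,n}$, that induces the given framing. Contractibility of its components would make the stratum a $K(\pi,1)$ for a group of mapping classes, in the spirit of the conjecture of Kontsevich--Zorich \cite{KZ1}.

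\subsection*{Previous works on the topology of strata}
\begin{itemize}
\item The components of strata were classified in \cite{KZ2}. Calderon--Salter \cite{CS} showed that for $g\ge5$ the monodromy of a non-hyperelliptic component is the stabilizer of its framing.
\item Hyperelliptic components and a few components of low genus are aspherical \cite{LM}. Chen--Huang--Qiu--Yu \cite{CHQY1,CHQY2} found non-aspherical strata and stability spaces, including the principal strata for $g\ge3$.
\item For strata with many simple zeros, Salter \cite{Sa} computed the fundamental group and Tosteson \cite{To} proved homological stability; see also \cite{CL}. These results do not cover strata with few zeros.
\end{itemize}

\subsection*{Symmetry as the only stable obstruction}
Call $(C,\omega)$ \emph{symmetric} if it has an involution $\iota$ with $\iota^*\omega=-\omega$. The symmetric differentials form the hyperelliptic and Prym loci, and many of these have a codimension that does not grow with $g$. Let $P^\circ(\Sigma)$ be their complement in $P(\Sigma)$.

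\begin{thmA}
For every $k\ge0$ there is $g_k$ such that the following hold for every framed surface $\Sigma$ of genus $g\ge g_k$ and with zeros of any positive orders.
\begin{itemize}
\item $P^\circ(\Sigma)$ is $k$-connected.
\item For $j\le k$ there is an isomorphism
\[\widetilde H_j(P(\Sigma);\ZZ)\cong\bigoplus_Z H_{j-2\operatorname{codim}_\CC Z}(Z;\ZZ),\]
where $Z$ runs over the connected loci on which one involution persists.
\end{itemize}
\end{thmA}

\begin{corB}
Let $g$ be large in terms of $k$.
\begin{enumerate}
\item The non-hyperelliptic part of $P(\Sigma)$ is the orbifold universal cover of its projectivized stratum component.
\item If some odd order occurs an odd number of times, as in $\H(2g-3,1)$, or if there are at least $k+3$ zeros, then $P(\Sigma)$ and $X(\Sigma)$ are $k$-connected.
\item Consider a non-hyperelliptic component of $\H(2g-2)$. Put $d=8$ if it has the spin parity of the hyperelliptic component, and $d=4$ otherwise. Its cover in (1) is $(d-1)$-connected, and $\pi_d$ is non-zero. It is free abelian on the components of the locus of double covers of curves of genus $d/4$.
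\end{enumerate}
\end{corB}

The proof is an induction on $k$. We first show that every $k$-sphere comes from surfaces of bounded genus, by gluing small meromorphic surfaces into their zeros. We then show that gluing in a surface of large genus kills the sphere. This needs two arguments, one for non-hyperelliptic pieces and one for hyperelliptic pieces, and the second is where symmetry is the obstruction. The scheme parallels homological stability for Hurwitz spaces \cite{EVW,LL}, with hyperelliptic pieces in the role of a subrack. The use of the Abel--Jacobi map in this subject goes back at least to \cite{Sa,CHQY2}. The proof gives no explicit value of $g_k$.

\subsection*{Contents}
In \S\ref{sec:strata} we introduce the spaces, and in \S\ref{sec:chords} the complex of chords. In \S\ref{sec:gen} we push spheres to the locus where a chord has collapsed. The two kinds of gluing are treated in \S\ref{sec:nonhyp} and \S\ref{sec:hyp}. The main statements are proved in \S\ref{sec:final}.

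\begin{table}[ht]
\caption{List of notations}
\begin{tabular}{cl}\hline
$X(\Sigma)$, $X^\circ(\Sigma)$ & the marked stratum and its non-symmetric part\\
$\Xb(\Sigma)$ & its bordification by multi-scale differentials\\
$s_B$, $T\oplus B$ & stabilization by a meromorphic surface $B$\\
$\A(\Sigma)$, $\Sigma/Q$ & the complex of chords, and $\Sigma$ cut along $Q$\\
$\Xh(\Sigma)$ & $X(\Sigma)$ with collapsed chords allowed\\
$Y_Q$ & the non-symmetric surfaces with $Q$ collapsed\\ \hline
\end{tabular}
\end{table}

\section{Strata of framed surfaces}\label{sec:strata}

\subsection{Marked strata}
A \emph{framed surface} $\Sigma$ is a compact connected oriented surface with non-empty boundary and a trivialization of its tangent bundle. Near each boundary circle the trivialization must be that of $z^mdz$ on the real blow-up of $0$, for some \emph{order} $m\ge0$. The $2m+2$ points of the circle where the vertical direction is normal are its \emph{prongs}. They point alternately up and down.

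A point of $X(\Sigma)$ is a translation surface with marked points, together with an identification of its blow-up with $\Sigma$. The identification respects directions on the boundary and the framing up to homotopy, and is taken up to isotopy; homotopies and isotopies are relative to the boundary. Thus $X(\Sigma)$ covers the stratum with labelled zeros and prongs, which is a smooth variety. Rescaling makes $X(\Sigma)\to P(\Sigma)$ a principal $\CC$-bundle. The same definitions apply to meromorphic differentials.

Marked points of order $0$ are \emph{regular}, and the others are \emph{true zeros}. Involutions are not required to preserve regular points. Write $X^\circ(\Sigma)$ for the non-symmetric part. Forgetting a regular point is a fibration with contractible fibre, so it does not change the homotopy type of $X$ or of $X^\circ$.

In period coordinates an involution $\iota$ persists on a linear subspace. Its complex codimension $\delta(\iota)$ is the rank of the invariant part of $H_1(C,\text{true zeros})$. If there are $n$ true zeros, then
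\begin{equation}\label{eq:delta}
\delta(\iota)\ge n/2-1 .
\end{equation}

\begin{proposition}\label{prop:zero}
If $\Sigma$ has genus at least $5$, then $X^\circ(\Sigma)$ is non-empty and connected.
\end{proposition}
\begin{proof}
The mapping class group orbits of framings are classified by the orders and, when these are even, by the Arf invariant \cite{Ka}. The same data classify the non-hyperelliptic components \cite{KZ2}, and their monodromy is the full stabilizer of the framing \cite{CS}. So $P(\Sigma)$ has exactly one non-hyperelliptic component. Its symmetric loci have positive complex codimension.
\end{proof}

\subsection{Multi-scale differentials and stabilization}
By \cite{BCGGM}, a projectivized stratum is the complement of a normal crossing divisor in a compact complex orbifold. Blowing this divisor up in the real sense and passing to marked surfaces gives a manifold with corners $\Xb(\Sigma)$ with interior $X(\Sigma)$.

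A point of $\Xb(\Sigma)$ is a nodal curve whose components are sorted into \emph{levels}, with gluing angles at the nodes. Each level carries a meromorphic differential, and lower levels are taken up to a positive factor. \emph{Horizontal} nodes are pairs of simple poles on one level with opposite residues. The other nodes join a zero to a pole on a lower level. The \emph{global residue condition} says that, for each component of the part above a level, the residues at its nodes with that level sum to zero.

A \emph{passage} is the gap between two consecutive levels. Its \emph{rank} is that of the subspace of $H_1(C,\text{zeros})$ carried by the part below it. Each passage and each horizontal node defines a boundary hypersurface, and leaving that hypersurface is called \emph{smoothing}. We use two facts \cite{BCGGM,CMZ}.
\begin{itemize}
\item[(M1)] Up to finite covers, an open boundary stratum of the orbifold is the product of the projectivized spaces of its levels. In $\Xb(\Sigma)$ each level can be rotated on its own.
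\item[(M2)] Local coordinates are given by smoothing parameters and by periods on the levels. On the lowest level these are actual periods, up to scale.
\end{itemize}
A point of $\Xb(\Sigma)$ is symmetric if it has an involution that negates all the differentials and respects the gluing angles. This is a closed condition on the isotropy group. So it is preserved, as is its negation, by flows and collars defined on the orbifold and by rotating a level.

Let $T$ be a framed surface. Let $B$ be a meromorphic translation surface, possibly disconnected, with a pole on each component. Match the poles with distinct marked points of $T$, a pole of order $m+2$ with a point of order $m$, and match their prongs. For $x\in X(T)$, placing $x$ above $B$ satisfies the global residue condition, by the residue theorem. Smoothing gives the \emph{stabilization}
\[s_B\colon X(T)\to X(T\oplus B),\]
which is well defined up to homotopy on compact sets and preserves non-symmetric surfaces. The corner structure gives the following.
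\begin{itemize}
\item Moving $B$ along a path changes $s_B$ by a homotopy.
\item The components of $B$ may be attached one at a time.
\item $s_{B'}s_B$ is the stabilization by a smoothing of the two levels $B,B'$.
\end{itemize}
Placing a new regular point near a zero is a stabilization, and is homotopy inverse to forgetting that point.

\subsection{Collapsing chords}
A \emph{chord} of $\Sigma$ is an isotopy class of embedded arcs from an up prong to a down prong, with winding number zero relative to the vertical. For instance, a vertical saddle connection is a chord. Let $\A(\Sigma)$ be the complex whose simplices are the sets $Q$ of chords such that
\begin{itemize}
\item the chords are disjoint, endpoints included, and their complement is connected;
\item every boundary circle of the cut surface contains an unused prong.
\end{itemize}
The cut surface is then a framed surface $\Sigma/Q$, whose prongs are the unused ones.

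Put $\Xh(\Sigma)=\bigsqcup_QX(\Sigma/Q)$, where $Q$ runs over the simplices and the empty set. We topologize it by letting the chords of $Q$ shrink to points. To be precise, triangulate $y\in X(\Sigma/Q)$. Opening its marked points along $Q$ replaces some corners of triangles by short, nearly vertical broken lines. The resulting polygons stay embedded when their sides vary a little. This gives a chart at $y$, whose coordinates are the periods of $y$ and one vector for each chord of $Q$, taken in the sector
\[\{w:|w|<\e,\ |\operatorname{Re}w|<\tfrac1{10}\operatorname{Im}w\}\cup\{0\}.\]
The non-symmetric part $\Xh^\circ$ is open. Let $Y_Q\subset\Xh^\circ$ be the set where at least the chords of $Q$ are collapsed. Pushing off the vertices of the sectors shows that the inclusions
\begin{equation}\label{eq:we}
X^\circ(\Sigma)\subset\Xh^\circ(\Sigma),\qquad X^\circ(\Sigma/Q)\subset Y_Q
\end{equation}
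are weak equivalences. For one chord $e$, the inclusion $Y_e\subset\Xh^\circ$ is thereby the stabilization by a genus zero surface whose only saddle connection is $e$.

Chords can be collapsed in the same way on the lowest level of a multi-scale differential. By (M2), their vectors are independent of the smoothing parameters. So a compact family can be pushed off a boundary hypersurface by an arbitrarily small homotopy that preserves the other hypersurfaces and the directions and vanishing of the chords.

We use two standard devices.
\begin{itemize}
\item \emph{General position.} By adding small cohomology classes, a $j$-dimensional family can be made to miss countably many submanifolds of real codimension greater than $j$. If $q$ chord vectors are to be kept fixed, we use only classes that vanish on them.
\item \emph{Selection.} Take a fine triangulation of a $d$-dimensional polyhedron. The stars of the barycentres meet only for nested simplices. We choose an object over each star, in order of dimension, avoiding conflicts with the fewer than $2^{d+1}$ objects chosen for its faces. At most $d+1$ objects are then present at any point.
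\end{itemize}

\section{The complex of chords}\label{sec:chords}

A chord with both ends on one boundary circle is a \emph{loop}. It is \emph{unbalanced} if its ends divide that circle into unequal angles.

\begin{lemma}\label{lem:nerve}
Let $\Sigma$ have large genus in terms of $k$. Then $\A(\Sigma)$ is $k$-connected. If a zero $z$ has large order in terms of $k$, the full subcomplex on the unbalanced loops at $z$ is also $k$-connected.
\end{lemma}
\begin{proof}
\emph{Tethered subsurfaces.} Let $J_1,\dots,J_N$ be disjoint intervals in the boundary of a surface $S$ of genus $h$. The complex of disjoint genus two subsurfaces tethered to $\bigcup J_i$ is $\frac{h-5}3$-connected \cite{Pu}. Let $\K(S)$ be the subcomplex with at most one tether on each interval. We claim that $\K(S)$ is $j$-connected if $N\ge j+2$ and $h\ge4j+6$.

This is clear for $j=-1$. In general call a simplex bad if each interval that it uses is used at least twice. A bad $p$-simplex has $p\ge1$ and uses at most $p$ intervals. Its link in the sense of \cite[\S2]{HV} is the complex $\K$ for the unused intervals on a surface of genus $h-2p-2$. By induction this is $(j-p)$-connected, so the link argument of \cite{HV} proves the claim.

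\emph{A zero $z$ of large order.} Choose many disjoint blocks of six consecutive prongs at $z$, with an interval in the middle of each. A framed genus two surface contains a non-separating curve of winding number $\pm1$ \cite{Ka}. For a vertex $v$ of $\K(\Sigma)$, take an arc from the second to the fifth prong of its block that runs along the tether and crosses such a curve once. Twisting along the curve turns it into a chord $\gamma(v)$, which is an unbalanced loop.

Let $a$ be a simplicial map from $S^k$ to either of the two complexes. For a simplex $\sigma$ of $S^k$, let $\K_\sigma$ be the complex $\K$ of $\Sigma/a(\sigma)$ for the blocks that $a(\sigma)$ does not touch. It is $k$-connected, and $\gamma$ maps it into the link of $a(\sigma)$. The space $\bigcup_\sigma\sigma\times\K_\sigma$ maps to $S^k$ with $k$-connected fibres, so this map has a section up to homotopy. On that space the maps induced by $a$ and by $\gamma$ are linearly homotopic. The latter factors through the $k$-connected complex $\K(\Sigma)$. Hence $a$ is null-homotopic.

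\emph{No zero of large order.} Then there are many true zeros. Use instead the complex of disjoint arcs that join distinct true zeros and have no common endpoint. For $n$ points on any surface it is $(\lfloor\frac{n-2}3\rfloor-1)$-connected \cite{BFMWZ}. Each such arc becomes a chord after rotating its ends. The previous paragraph applies, with the zeros untouched by $a(\sigma)$ in place of the blocks.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $k\ge1$, and let $\A'\subset\A(\Sigma)$ be a $k$-connected full subcomplex. Suppose that $\Xh^\circ$ is connected and that $Y_Q$ is $(k-1)$-connected for $1\le|Q|\le k+2$. Let $f\colon S^k\to\Xh^\circ$ send a neighbourhood of each point into some $Y_e$ with $e\in\A'$. Then $[f]$ is a product of conjugates of classes from the groups $\pi_kY_e$, $e\in\A'$.
\end{lemma}
\begin{proof}
Triangulate $S^k$ so that the star of each vertex $v$ is sent into some $Y_{a(v)}$. Then $a$ is a simplicial map to $\A'$, and it extends over a triangulated $(k+1)$-disc. Extend $f$ over the dual cells in order of increasing dimension, sending the cell dual to $\sigma$ into $Y_{a(\sigma)}$. This is possible when $\dim\sigma\ge1$, because that cell has dimension at most $k$. The remaining cells are bounded by $k$-spheres in the spaces $Y_{a(v)}$.
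\end{proof}

\section{Pushing spheres to collapsed chords}\label{sec:gen}

\begin{proposition}\label{prop:push}
Let $k\ge1$, and let $\Sigma$ have no regular points and large genus in terms of $k$. Every map $f\colon S^k\to X^\circ(\Sigma)$ is homotopic in $\Xh^\circ$ to a map that sends a neighbourhood of each point into some $Y_e$.
\end{proposition}

\subsection{Deep faces}
The first step is an Andreotti--Frankel argument.

\begin{lemma}\label{lem:deep}
The map $f$ is homotopic, through non-symmetric points of $\Xb(\Sigma)$, to a map that lies over boundary strata of complex dimension at most $3k$.
\end{lemma}
\begin{proof}
Let $D$ be an open stratum of the compact orbifold, possibly the interior, of dimension $d>3k$. We construct a proper function $\Phi\ge0$ on $D$ whose Hessian has at least $d/3$ positive eigenvalues at each critical point.

The space of a level is a product of holomorphic strata $\H_i$ and of a variety $V$, which residue conditions cut out in a product of meromorphic strata.
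\begin{itemize}
\item Projectivized meromorphic strata are affine \cite{Ch}, so $V/\CC^*$ is affine. So is $\mathbb P\H_i$ in genus one. These factors have strictly plurisubharmonic exhaustions.
\item In genus $h\ge2$, Mondello \cite{Mo} gives an exhaustion of $\mathbb P\H_i$ whose Levi form has at most $h$ non-positive eigenvalues. It is the logarithm of the area plus a continuous strictly plurisubharmonic term, which we smooth by Richberg's theorem. As $\dim\mathbb P\H_i\ge2h-1$, at least a third of the eigenvalues are positive.
\item The remaining coordinates are the relative scales of the factors of one level. For these take the squares of the logarithms of the ratios of areas, using any smooth norm for $V$.
\end{itemize}
Make the same choices on isomorphic factors, add all these functions, and perturb the sum to an orbifold Morse function $\Phi$.

The points whose upward gradient line converges to a critical point form submanifolds of codimension at least $d/3>k$. By general position $f$ avoids them outside a collar of the boundary of the face over $D$. The lifted flow then carries the rest of the family into that collar, and we retract the collar. All this preserves non-symmetric points. Now treat the strata in order of decreasing dimension.
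\end{proof}

Call a level \emph{rigid} if its space of differentials is one-dimensional. Its saddle connections are then parallel, so it is a ribbon graph with half-planes and half-infinite cylinders attached. Form the directed graph dual to it, whose vertices are the horizontal nodes of the level and the components of the part above. The residue conditions say that the edge lengths are a circulation on this graph. As the circulation is positive and unique up to scale, the edges form a single directed cycle. There are three cases.
\begin{itemize}
\item A \emph{cylinder level} has a horizontal node. Each of the two half-cylinders at that node is bounded by one edge.
\item A \emph{linking level} has no horizontal node, and joins two or more components of the part above.
\item A \emph{chord level} has a single edge, both of whose sides face the same component of the part above. It raises the rank of the passage by one.
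\end{itemize}

\begin{lemma}\label{lem:dich}
Given $N_1$ and $L$, let the genus be large. A point over a stratum of dimension at most $3k$ satisfies one of the following.
\begin{enumerate}
\item It has $N_1$ cylinder levels.
\item It has $L$ consecutive chord levels, and the part above any passage has at most $N_1+6k$ components.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d_j$ be the dimensions of the level spaces, so that $\sum(d_j-1)\le3k$. The relative homology classes that have zero intersection with all horizontal nodes form a space of dimension $\sum d_j$, which contains the classes of these nodes. Hence $2g\le2\sum d_j$, and there are at least $g-3k$ levels. At most $3k$ of them are not rigid.

Go down through the levels. A rigid level starts a new component only if it is a cylinder level, and then it starts one. Any other level starts at most $d_j$, since new components scale independently. So if (1) fails, at most $N_1+6k$ components are ever started, and there are at most that many linking levels. Thus all but a bounded number of levels are chord levels.
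\end{proof}

\subsection{Corridors}
A \emph{corridor} is either a maximal flat cylinder that is not vertical, or a maximal infinite horizontal strip on the lowest level whose two ends lead to the same component of the part above. It is \emph{simple} if each of its two sides passes through exactly one marked point, once.

To \emph{close} a simple corridor, choose a saddle connection $e$ across it, shear the corridor until $e$ is vertical, and then shrink $e$ to a point. For a strip this respects the global residue condition. The curve along the corridor meets $e$ once, so $e$ is non-separating, and closing collapses the chord $e$. Several corridors can be closed independently. The surfaces met on the way are called \emph{states}, \emph{supported} on the corridors that have been changed.

Simplicity is an open condition. It remains so when nearby surfaces have short vertical chords that were collapsed before, because the prong that enters the corridor then starts from the tip of those chords.

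An involution \emph{preserves} a simple corridor if it acts on it by the half-turn that exchanges its two marked points. It then induces an involution of every state obtained by changing that corridor.

\begin{lemma}\label{lem:safe}
Let $y$ be non-symmetric, and let $\C$ be a set of disjoint simple corridors of $y$. Call an involution of a state \emph{tame} if it preserves all but $b$ members of $\C$. There is $E\subset\C$, of size bounded in terms of $b$ and $k$, such that no state supported on at most $k+1$ members of $\C\setminus E$ has a tame involution.
\end{lemma}
\begin{proof}
Take a maximal family of disjoint sets $Q_1,\dots,Q_p$ of size at most $k+1$, each supporting a state $y_i$ with a tame involution $\iota_i$. Let $E$ be their union. We must bound $p$.

A simple corridor is adjacent to at most four others. So if $p$ is large, counting gives $i\ne j$ with these properties: $\iota_i$ preserves the members of $Q_j$; $\iota_j$ preserves those of $Q_i$; no member of $Q_i$ is adjacent to one of $Q_j$; and both involutions preserve a further corridor.

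Both then induce involutions of the state in which the two changes are made together. These agree on the further corridor, hence everywhere. So $\iota_j$ restricts to the complement of $Q_j$ in $y$, and $\iota_i$ restricts to the complement of $Q_i$. The restrictions agree on the overlap and define an involution of $y$, a contradiction.
\end{proof}

We apply this in families, as follows. Let $K\subset S^k$ be compact. Over a neighbourhood of $K$, let a non-symmetric family have $N$ labelled corridors, of which all but $b$ are simple at each parameter. Suppose that $N$ is large in terms of $b$ and $k$, and that every involution of every state supported on at most $k+1$ of them is tame.

By Lemma~\ref{lem:safe} and openness, each parameter has a neighbourhood with a bounded set of corridors to be avoided. Triangulate so finely that the star of each vertex lies in such a neighbourhood. Select for each simplex a corridor that is allowed at all its vertices and differs from those of its faces. Close it over the star of the barycentre, using a cut-off function. Nested simplices share a vertex, so all the states that occur are non-symmetric. At most $k+1$ corridors are changed at each parameter, and a chord is collapsed near every point of $K$. We call this \emph{closing over $K$}.

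\subsection{Proof of Proposition~\ref{prop:push}}
Put $q=(k+1)^2$. Choose $N_1$ large in terms of $k$, then $N_2$ large in terms of $N_1$, and let $L=(k+2)N_2$.

\smallskip\noindent\emph{Step 1: a cover.}
Apply Lemma~\ref{lem:deep}, followed by a map that retracts a neighbourhood of each closed face onto it. Then each point of $S^k$ has a neighbourhood that is sent into the closure of a face as in Lemma~\ref{lem:dich}. Cover $S^k$ by compact sets $K_i$ with small neighbourhoods $U_i$ of this kind. We may colour them with $k+1$ colours so that sets $U_i$ of one colour are disjoint.

If $U_i$ is of type (1), choose a horizontal node on each of $N_1$ cylinder levels. If it is of type (2), choose as its \emph{window} $N_2$ consecutive chord levels, lying between the ranks $aN_2$ and $(a+1)N_2$, where $a$ is congruent to the colour modulo $k+1$. Overlapping sets $U_i$ then have disjoint windows. Rotate the levels of each window so that their edges are vertical near $K_i$. Smooth all horizontal nodes to cylinders of modulus greater than $2$.

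We will close corridors over each $K_i$ in turn. At any parameter at most $q$ chords are in use, and all perturbations keep their vectors fixed.

\smallskip\noindent\emph{Step 2: windows.}
Smooth the passages in order of increasing rank, each by a very small homotopy. Pause before smoothing the passage at the top of the window of $U_i$. Near $K_i$ the lowest level now has $N_2$ horizontal strips, one across each edge of the window. They are corridors, by the definition of a chord level. Their heights are distinct, and exceed those of all other horizontal strips of that level.

Suppose that $m$ of them are not simple. Choose a horizontal saddle connection on the boundary of each, which gives $m'\ge m/2$ distinct connections, and cut the surface along them. At most $N_1+6k$ pieces contain one of our strips. Each other piece has at least two of the connections on its boundary, as none is null-homologous, and no connection borders two such pieces. So the connections span a space of rank at least
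\[m'-(m'/2+N_1+6k)\ge m/4-N_1-6k.\]
Requiring them to be horizontal is a condition of real codimension at least this rank minus $q$. By general position, $m$ is bounded in terms of $k$ and $N_1$.

An involution of a state permutes the maximal horizontal strips of the lowest level and preserves their heights. So it preserves each of our simple strips, except those that were changed, those that touch a regular point, and a bounded number that are sent to such strips. A state has at most $2q$ regular points, so every involution is tame for a bounded $b$.

Close over $K_i$, and resume smoothing. The upper levels are unchanged, so the later windows persist. So do the cylinders chosen in Step~1. After the last smoothing, we also push the whole homotopy off the boundary hypersurfaces. We now have a family in $\Xh^\circ$.

\smallskip\noindent\emph{Step 3: cylinders.}
Treat the sets $K_i$ of type (1) one after another. Near $K_i$ we have $N_1$ cylinders with cores $c_1,c_2,\dots$, ordered from the lowest level upwards. At most $q$ have been changed at any parameter, and we ignore those. Closing one corridor does not alter the boundary of any other cylinder.

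Let $W_j$ be the homology carried below the level of $c_j$. Then $c_j\notin W_j$ and $c_j\in W_{j+1}$. On its own level each side of the cylinder was a single edge. So if the cylinder is not simple, its boundary contains a saddle connection $\gamma_j$ with class in $W_j$. A cylinder that is vertical or not simple therefore satisfies one of the equations
\[\operatorname{Re}\int_{c_j}\omega=0,\qquad\operatorname{Im}\Big(\int_{\gamma_j}\omega\Big/\int_{c_j}\omega\Big)=0.\]
These equations are triangular with respect to the flag $(W_j)$. For all but $q$ values of $j$, we can vary the period of $c_j$ while fixing $W_j$ and the chords in use. By general position, all but a bounded number of the cylinders are simple corridors.

Let $\iota$ be an involution of a state. Two cylinders of modulus greater than $1$ cannot cross. So $\iota$ sends each unchanged corridor bounded by true zeros either to one of these corridors or to a cylinder disjoint from them all. Let $e_j$ be a saddle connection across the $j$-th. If $\iota$ moves $m$ of the corridors, intersecting with the cores shows that the invariant classes $e_j+\iota e_j$ have rank at least $m/2$. Thus every involution with $\delta(\iota)\le k+q+1$ is tame for a bounded $b$.

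Surfaces with such an involution form a closed set, so we can close over $K_i$ while avoiding them. The other symmetric loci have real codimension greater than $k+1$ even with $q$ chords fixed, and general position moves the homotopy off them. After the last $K_i$, a chord is collapsed near every point.\qed

\section{Non-hyperelliptic stabilizations}\label{sec:nonhyp}

\subsection{Solving the Abel--Jacobi equation}

\begin{lemma}\label{lem:AJ}
Let $T$ have genus $h\ge2$, and let $z$ be a zero of $T$. There is a connected surface $B_0$, with one pole matched with $z$ and with as many true zeros as we like, such that $s_{B_0}\colon X(T)\to X(T\oplus B_0)$ is zero on $\pi_k$ for all $k\ge1$. It depends only on the orders of $T$ and of $z$.
\end{lemma}
\begin{proof}
Let $m$ be the order of $z$ and put $r=2h$. Let $\mathcal M$ be the moduli space of curves with the marked points of $T$ and a tangent direction at $z$. A labelled horizontal direction at $z$ maps $X(T)$ to the Teichm\"uller space of $\mathcal M$.

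The stratum and $\mathcal M$ both retract onto compact subsets. So there is a compact $K\subset\mathcal M$ with this property: every sphere in $X(T)$ is homotopic to one whose image bounds a disc $\Delta$ in the part of Teichm\"uller space over $K$. Over $K$ choose a continuous family of coordinates $w$, $|w|\le3$, centred at $z$, adapted to the tangent direction and avoiding the other marked points.

Let $D$ be the divisor of the marked points with their orders. The class of $\mathcal O(D)\otimes K_C^{-1}$ in the Jacobian lifts over $\Delta$ to a continuous function
\[v\in H^0(K_C)^*=H_1(C;\RR),\qquad v|_{\partial\Delta}=0.\]
We have no bound on $v$. We will find points $x_1,\dots,x_M$ and $u_1,\dots,u_N$, with $M$ and $N$ independent of $\Delta$, such that
\begin{equation}\label{eq:abel}
\sum_j\int_z^{x_j}+\sum_j\int_z^{u_j}=-v .
\end{equation}

\emph{Reducing to a bounded error.} Cover $K$ by finitely many charts over which the family of curves is trivialized compatibly with $w$. Let $(\rho_c)$ be a subordinate partition of unity. Take $M>\max(r,m+1)$ large, and place the $x_j$ at the solutions of $w^M=2^M$.

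In each chart $c$ choose $2h$ embedded annuli whose cores $a_{c,i}$ form a homology basis. They are to avoid the marked points and the disc $|w|\le3/2$. Each annulus is assigned its own point $x_j$, which lies on its core and in no other annulus. Let $\phi^t_{c,i}$ be the flow that rotates the annulus with speed $\chi_{c,i}\in[0,1]$, where $\chi_{c,i}=1$ on the core.

Write $-\rho_cv=\sum_is_{c,i}a_{c,i}$. Apply these flows to all the $x_j$, one flow after another, for the times
\[t_{c,i}=s_{c,i}\Big/\sum_j\chi_{c,i}(x_j),\]
evaluated at the current positions. The denominator is at least $1$, because the assigned point has not yet moved. Each flow changes $\sum\int_z^{x_j}$ by $s_{c,i}a_{c,i}$ up to a bounded error. The points stay distinct, vary continuously and do not move over $\partial\Delta$. At the end $|v+\sum\int_z^{x_j}|\le A$, with $A$ independent of $\Delta$.

\emph{Correcting a bounded error.} We claim the following for large $N$. If $0<\e\le1$ and $|y|\le A\e^r$, there are distinct points $u_j$ with $\e/2<|w|<3\e/2$ and $\sum\int_z^{u_j}=y$, depending continuously on all the data.

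Write $\int_z^w=\sum_{i\ge1}G_iw^i$, where $G_i\in H^0(K_C)^*$ and $|G_i|=O(3^{-i})$. No holomorphic form vanishes to order $2h-1$, so $G_1,\dots,G_r$ span. Choose continuous linear forms $R_i$ with $y=\sum_{i\le r}R_i(y)G_i$. With $\zeta=e^{2\pi\sqrt{-1}/N}$ and $b\in\CC^r$, put
\[u_j=\e\,\zeta^j\Big(1+\frac1N\sum_{l\le r}b_l\zeta^{-jl}\Big),\qquad p_i(b)=\sum_{j=1}^N(u_j/\e)^i.\]
Let $b$ stay in a fixed ball. For large $N$ the $u_j$ are distinct. Expanding the powers shows that, as $N\to\infty$,
\[p_i(b)\to ib_i\quad(i\le r),\qquad\sum_{i>r}3^{-i}|p_i(b)|\to0,\]
uniformly and with derivatives. It suffices to solve
\[p_i(b)=\e^{-i}R_i\Big(y-\sum_{l>r}\e^lp_l(b)G_l\Big),\qquad i\le r.\]
The right side is a bounded constant plus a $C^1$-small map, uniformly in $\e$. The contraction principle proves the claim. It also shows that $b\to0$ when $\e\to0$ and $y=o(\e^r)$.

\emph{The null-homotopy.} The claim with $\e=1$ solves \eqref{eq:abel} over $\Delta$. By Abel's theorem
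\[D+\sum x_j+\sum u_j-(M+N)z\]
is canonical. So $\Delta$ lifts to a marked projectivized stratum of differentials with one pole.

Over $\partial\Delta$, now move the $x_j$ to the solutions of $w^M=(2\e)^M$ and let $\e$ go from $1$ to $0$. Here $\sum\int_z^{x_j}=O(\e^M)$, so the claim keeps \eqref{eq:abel} solved, provided that $A$ was chosen large enough. In the limit we obtain the original surface on top of the fixed rational surface
\[B'=(u^N-1)(u^M-2^M)\,u^{m-M-N}du,\qquad u=w/\e.\]
We take $N>m+1$, so the residues of $B'$ vanish. Thus stabilization by $B'$ kills the sphere, in the meromorphic stratum.

Finally choose $N$ with $M+N-m$ even. Glue a fixed holomorphic surface $W$ with one zero of order $M+N-m-2$ above the remaining pole. The composite is the smoothing of $B'$ with two surfaces above it, whose relative scale is a free parameter. Making $W$ small identifies the composite with $s_{B_0}$, where $B_0$ is $B'$ with $W$ glued in at $u=0$. It has $M+N$ simple zeros.
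\end{proof}

\subsection{Changing the attached surface}
We use Boissy's classification \cite{Bo} for genus at least $3$ and poles of order at least $2$. Every such stratum is non-empty. It has one hyperelliptic component if its orders are
\[(2n,-2p),\quad(n,n,-2p),\quad(2n,-p,-p)\quad\text{or}\quad(n,n,-p,-p),\]
and none otherwise. It has two non-hyperelliptic components, distinguished by spin parity, if all orders are even, and one otherwise.

\begin{proposition}\label{prop:nonhyp}
Given $k\ge1$ and $T$ of genus at least $2$, let $B$ be connected, of large genus and not in a hyperelliptic component. Then $s_B\colon X^\circ(T)\to X^\circ(T\oplus B)$ is zero on $\pi_k$.
\end{proposition}
\begin{proof}
We stack four levels.
\begin{itemize}
\item $B_1$ has genus zero, the poles of $B$ and a single zero.
\item $B_0$ is given by Lemma~\ref{lem:AJ} for $T\oplus B_1$ at that zero, with more than $k+4$ true zeros.
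\item $B_2$ has genus zero, a pole for each zero of $B_0$, and a single zero.
\item $B_3$ has one pole, the zeros of $B$, and the remaining genus.
\end{itemize}
The first three have bounded genus, so $B_3$ has genus at least $3$. Choose it not hyperelliptic; then the smoothing of the stack is not hyperelliptic either. If all orders of $B$ are even, so is the order of the pole of $B_3$. Parity is additive across this separating node, so we can give the smoothing the parity of $B$.

The smoothing is then in the component of $B$. Hence, for some matching of poles and prongs, $s_B$ is homotopic to $s_{B_3}s_{B_2}s_{B_0}s_{B_1}$. By Lemma~\ref{lem:AJ}, a sphere becomes null-homotopic in $X(T\oplus B_1\oplus B_0)$. By \eqref{eq:delta} the symmetric loci there have real codimension greater than $k+1$, so the null-homotopy can be moved off them.
\end{proof}

\section{Hyperelliptic stabilizations}\label{sec:hyp}

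\begin{proposition}\label{prop:hyp}
Let $T$ have no regular points, and let $z$ be a zero of even order. Let $H$ have large genus and lie in the hyperelliptic component of a stratum with one zero and one pole, matched with $z$. For every $f\colon S^k\to X^\circ(T)$, the map $s_Hf$ is homotopic in $\Xh^\circ(T\oplus H)$ to a map that sends a neighbourhood of each point into some $Y_e$, where $e$ is an unbalanced loop at the zero of $H$.
\end{proposition}

The non-symmetric part of the stratum of $T$ with labelled prongs retracts onto a compact polyhedron $K$. We may assume that $f$ lies over $K$. All constructions will be made for the family $(T_s)_{s\in K}$, so the genus required of $H$ does not depend on $f$.

\subsection{Holes and doors}
A \emph{hole} is a disc $\Omega\subset T_s$ that contains $z$ and no other zero and has an isometric involution $\iota$, with derivative $-1$, fixing $z$. Its boundary is a smooth embedded curve $\gamma\colon\RR/2\ZZ\to T_s$ with $\gamma(t+1)=\iota\gamma(t)$. A small round disc is a hole, since $z$ has even order.

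Inscribe in $\gamma$ an $\iota$-invariant polygon with $2M$ short sides, where $M$ is even. Remove its interior and glue each side to its $\iota$-image by a translation. All the vertices become one zero, and the genus grows by $M/2$. Done in the infinite cone, this surgery gives a surface in the hyperelliptic component. So for the round hole it is the stabilization $s_H$, and any deformation of the hole gives a homotopy of $s_H$.

Let $\phi_t$ be the flow in a direction $\theta$. The hole is \emph{$\theta$-reversible} if
\[\iota\phi_tx=\phi_{-t}\iota x\]
whenever $x,\phi_tx\in\Omega$ and neither trajectory meets a zero. Failure of this identity is an open condition, and it persists when the hole is enlarged.

A \emph{$\theta$-door} is a segment in direction $\theta$ that avoids the zeros and meets $\overline\Omega$ only at its ends $p,p'$, transversally. It is cut into two parts, starting at $p$ and at $p'$. Their \emph{twins} are the segments of the same lengths and opposite directions that start at $\iota p$ and $\iota p'$. We require that the twins avoid the zeros, the door and each other, and meet $\overline\Omega$ only at their starting points. A door persists under small perturbations and has many disjoint parallel copies.

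\begin{lemma}\label{lem:door}
\begin{enumerate}
\item A hole that is not $\theta$-reversible has a $\theta$-door.
\item If $T_s$ is not symmetric and $\theta$ is parallel to no non-zero relative period, then no hole is $\theta$-reversible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For almost every $p\in\gamma$, the line in direction $\pm\theta$ that leaves $\Omega$ at $p$ returns transversally at a point $Rp$, after a time $\tau(p)$. If $\tau(p)<\tau(\iota p)$, this segment is a door when cut near $Rp$. If $\tau\iota=\tau$ almost everywhere but $R\iota p\ne\iota Rp$, it is a door when cut at its midpoint. So without doors $\tau\iota=\tau$ and $R\iota=\iota R$ almost everywhere. This gives reversibility for almost all trajectories, and for the rest by continuity.

(2) There are no saddle connections in direction $\theta$, so the flow is minimal. Suppose that $\Omega$ is reversible, and that the ray from $x\in\Omega$ hits a zero at time $t$. If the opposite ray from $\iota x$ hit no zero, it would be in $\Omega$ at some later time. By reversibility, the rays on the two sides of $x$ would then converge to one point at that time. But they follow different separatrices. So the opposite ray hits a zero, at a time $t'$.

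Adding the two paths from $z$ shows that $(t-t')e^{\sqrt{-1}\theta}$ is a relative period. Hence $t=t'$. Therefore $\phi_tx\mapsto\phi_{-t}\iota x$ is defined away from the zeros. It is single-valued by reversibility, and it is a local isometry with derivative $-1$. So $T_s$ is symmetric.
\end{proof}

Suppose that a continuous family of holes has $\theta$-doors over a closed set $K'\subset K$. Locally there are as many disjoint doors as we like. A door and its twins lie on three trajectories outside $\Omega$, so they meet at most six members of any disjoint family. Selection therefore gives finitely many open sets covering $K'$, each with a continuous door, such that the doors present at any one parameter are disjoint, twins included. If the sets are small, we may tilt the doors slightly so that their ends have constant parameters on $\gamma$. We call this a \emph{system of doors}.

\begin{lemma}\label{lem:vertical}
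The round holes over $K$ can be deformed through holes to a family that has a vertical door at every parameter.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:door}(2), $K$ is covered by closed sets $K_1,\dots,K_p$ with non-vertical directions $\theta_i$, such that the round hole is not $\theta_i$-reversible over $K_i$. The same holds for every larger hole. We enlarge the holes once for each $i$.

At the $i$-th step take a system of $\theta_i$-doors over $K_i$. From each end of a door, push a thin finger of $\Omega$ along it, slightly past the cut point. Let the two fingers run on opposite sides of the door, and push their $\iota$-images along the twins. Use cut-off functions, so that over $K_i$ at least one pair of fingers is fully extended.

If the fingers are thin, a very short vertical segment joins them near the cut point, while the $\iota$-images of its ends are far apart. So over $K_i$ the hole is not vertically reversible, and later steps keep it so. Lemma~\ref{lem:door}(1) concludes.
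\end{proof}

\subsection{Proof of Proposition~\ref{prop:hyp}}
Deform the holes as in Lemma~\ref{lem:vertical}, and take a system of vertical doors over $K$. At most $d=\dim K+1$ of them are present at any parameter. Choose the vertices of the polygon at constant parameters, so that they include the ends of all the doors and are fine enough throughout the deformation. This is possible for every large even $M$.

Now pull the two vertices at the ends of a door along it to the cut point, and pull their $\iota$-images along the twins. Again use cut-off functions, so that near each parameter some door is shut completely. What remains of a door is a nearly vertical saddle connection $e$ from the zero to itself, and its length tends to $0$.

The two sides of the polygon at $p$ are glued to the two sides at $\iota p$, which is not the end of any door present. So we can pass from one side of $e$ to the other without crossing a door. Hence the shut doors form a simplex of $\A(T\oplus H)$, and we have a homotopy in $\Xh$.

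Rotation by half the total angle at the zero takes the corner at $p$ to the corner at $\iota p$. Since $p'\ne\iota p$, the loop $e$ is unbalanced.

It remains to keep the homotopy non-symmetric. The ends of the doors and their $\iota$-images divide $\gamma$ into intervals. In each $\iota$-pair of intervals, let the polygon have $d+1$ extremely short sides, with their $\iota$-images. Place them far from each other and from the ends of the doors, and give all of them widely different lengths. Throughout the compact family, the only other saddle connections that can have these lengths are the at most $d$ shrinking doors. So an involution of one of our surfaces reverses at least one side in each interval.

If it reverses a side, it maps the next corner to the $\iota$-image of that corner, which has the same angle. So it reverses the next side as well. Thus it reverses every side.

If a door is shut at $p$, this is impossible: the two sides at $\iota p$ bound a corner, whereas those at $p$ no longer do. If no door is shut, the involution acts on the complement of the polygon in $T_s$ and agrees with $\iota$ along its boundary. It then extends to $T_s$, which is not symmetric. \qed

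\section{The stable range}\label{sec:final}

\subsection{Final statement}

\begin{theorem}\label{thm:main}
For each $k\ge0$ there is $g_k$ such that $X^\circ(\Sigma)$ is $k$-connected for every framed surface $\Sigma$ of genus at least $g_k$.
\end{theorem}
\begin{proof}
The case $k=0$ is Proposition~\ref{prop:zero}. Let $k\ge1$ and assume the theorem for $k-1$. Cutting a chord lowers the genus by at most one. So by \eqref{eq:we}, the hypothesis of Lemma~\ref{lem:fill} on the spaces $Y_Q$ holds in large genus.

Combine that lemma with Proposition~\ref{prop:push} and Lemma~\ref{lem:nerve}. They give $g'\ge6$ such that, in genus at least $g'$ and without regular points, $\pi_kX^\circ(\Sigma)$ is normally generated by the images of the groups $\pi_kX^\circ(\Sigma/e)$. Forget regular points and repeat. The dimension drops each time, so we obtain:
\begin{itemize}
\item[$(*)$] In genus at least $g'$, the group $\pi_kX^\circ(\Sigma)$ is normally generated by the images of stabilizations $s_B$ from surfaces $T$ of genus $g'-1$ without regular points.
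\end{itemize}
There are finitely many such $T$ up to isomorphism. The poles of $B$ therefore have bounded total order. When $\Sigma$ has large genus, so does some component of $B$. We attach that component first, and so may assume that $B$ is connected and of large genus.

If $B$ is not in a hyperelliptic component, Proposition~\ref{prop:nonhyp} shows that $s_B$ is zero on $\pi_k$.

Suppose that it is. By Boissy's list, $B$ has one pole or two of equal order, and likewise for its zeros. Stack three hyperelliptic levels $B_1,H,B_2$. Here $H$ has one pole and one zero, $B_1$ has genus zero and joins the two poles, and $B_2$ has genus zero and splits the zero in two. We omit $B_1$ or $B_2$ when it is not needed. The symmetric smoothing of this stack lies in the unique hyperelliptic component. So $s_B$ factors through
\[s_H\colon X^\circ(T_1)\to X^\circ(\Sigma_1),\qquad T_1=T\oplus B_1,\quad\Sigma_1=T_1\oplus H,\]
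and there are finitely many possible $T_1$. Let $z$ be the zero of $H$, which has large order.

By Proposition~\ref{prop:hyp} and Lemmas~\ref{lem:nerve} and~\ref{lem:fill}, the image of $s_H$ on $\pi_k$ lies in the subgroup normally generated by the groups $\pi_kX^\circ(\Sigma_1/e)$, for unbalanced loops $e$ at $z$. Apply $(*)$ to $\Sigma_1/e$. We are left with stabilizations from surfaces $T'$ of genus $g'-1$, by smoothings of stacks whose lowest level is $e$.

Let $B'$ be the component of such a smoothing that contains $z$. Its poles have bounded total order and $z$ has large order, so $B'$ has large genus. The loop $e$ is its only shortest saddle connection. A hyperelliptic involution would reverse $e$ and rotate $z$ by half its angle, which would make $e$ balanced. So $B'$ is not in a hyperelliptic component. Attaching $B'$ first, Proposition~\ref{prop:nonhyp} kills these classes too. Hence $\pi_kX^\circ(\Sigma)$ is trivial.
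\end{proof}

\subsection{Proofs of Theorem A and Corollary B}
The first part of Theorem~A is Theorem~\ref{thm:main}, since $X\to P$ is a $\CC$-bundle. It gives $\widetilde H_j(P)\cong H_j(P,P^\circ)$ for $j\le k$.

If a differential has two distinct involutions, their product is a non-trivial translation automorphism. The quotient by it has genus at most $(g+1)/2$, so such differentials lie in complex codimension at least $g-1$. For large $g$ we may discard them without changing homology in our range. The remaining symmetric differentials form a disjoint union of closed complex submanifolds, and the Thom isomorphism gives the second part.

We turn to Corollary~B.

(1) In a non-hyperelliptic component the symmetric loci have real codimension at least $2$. So $\pi_1P^\circ$ surjects onto its fundamental group, which is therefore trivial.

(2) An involution with $\iota^*\omega=-\omega$ can only fix zeros of even order. So in the first case $P=P^\circ$. In the second case \eqref{eq:delta} shows that the symmetric loci have real codimension greater than $k$, so $\pi_jP^\circ\to\pi_jP$ is onto for $j\le k$.

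(3) The symmetric differentials in $\H(2g-2)$ whose quotient has genus $q$ are the double covers of the quadratic differentials in $\mathcal Q(2g-3,-1^{2g+1-4q})$. For large $g$ these exist for $q=0,1,2$ \cite{MS}, and they have complex codimension $2q$. The case $q=0$ is the hyperelliptic component.

By \cite{La}, the spin parity of the cover is $\lfloor|n_+-n_-|/4\rfloor$ modulo $2$, where $n_\pm$ counts the singularities of order $\pm1$ modulo $4$. So the parity alternates with $q$. The loci with $q=1,2$ are not hyperelliptic, since for large $g$ two loci of small codimension cannot meet.

Hence the smallest $q$ that occurs in our component is $d/4$. Theorem~A shows that the reduced homology of the cover vanishes below degree $d$, and that $H_d$ is free on the components of this locus. Part (1) and the Hurewicz theorem finish the proof.\qed

\subsection{Further study}
We have treated framings and holomorphic differentials only. For a non-orientable line field, for surfaces with marked points on the boundary, and for the Calabi--Yau categories of \cite{IQZ}, one needs quadratic differentials with poles or exponential singularities. We expect symmetry to be the only stable obstruction there as well, but we have not proved it. It would also be interesting to know whether $g_k$ can be taken linear in $k$.

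\begin{thebibliography}{BFMWZ}
\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, M.~M\"oller, The moduli space of multi-scale differentials, arXiv:1910.13492.
\bibitem[Bo]{Bo} C.~Boissy, Connected components of the strata of the moduli space of meromorphic differentials, arXiv:1211.4951.
\bibitem[BS]{BS} T.~Bridgeland, I.~Smith, Quadratic differentials as stability conditions, Publ. Math. IH\'ES 121 (2015).
\bibitem[BFMWZ]{BFMWZ} K.-U.~Bux, M.~Fluch, M.~Marschler, S.~Witzel, M.~Zaremsky, The braided Thompson's groups are of type $F_\infty$, arXiv:1210.2931.
\bibitem[CS]{CS} A.~Calderon, N.~Salter, Framed mapping class groups and the monodromy of strata of Abelian differentials, arXiv:2002.02472.
\bibitem[Ch]{Ch} D.~Chen, Nonvarying, affine, and extremal geometry of strata of differentials, arXiv:2209.05539.
\bibitem[CHQY1]{CHQY1} D.~Chen, J.~Huang, Y.~Qiu, F.~Yu, Non-asphericity of strata of genus-one differentials and stability spaces, arXiv:2606.24135.
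\bibitem[CHQY2]{CHQY2} D.~Chen, J.~Huang, Y.~Qiu, F.~Yu, Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory, arXiv:2612.02401.
\bibitem[CL]{CL} D.~Chen, H.~Larson, Independence of tautological classes and cohomological stability for strata of differentials, arXiv:2603.23850.
\bibitem[CMZ]{CMZ} M.~Costantini, M.~M\"oller, J.~Zachhuber, The Chern classes and Euler characteristic of the moduli spaces of Abelian differentials, Forum Math. Pi 10 (2022).
\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh, C.~Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, Ann. of Math. 183 (2016).
\bibitem[HKK]{HKK} F.~Haiden, L.~Katzarkov, M.~Kontsevich, Flat surfaces and stability structures, Publ. Math. IH\'ES 126 (2017).
\bibitem[HV]{HV} A.~Hatcher, K.~Vogtmann, Tethers and homology stability for surfaces, Algebr. Geom. Topol. 17 (2017).
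\bibitem[IQZ]{IQZ} A.~Ikeda, Y.~Qiu, Y.~Zhou, Graded decorated marked surfaces: Calabi--Yau-$\mathbb X$ categories of graded gentle algebras, preprint (2020).
\bibitem[Ka]{Ka} N.~Kawazumi, The mapping class group orbits in the framings of compact surfaces, Q. J. Math. 69 (2018).
\bibitem[KQ]{KQ} A.~King, Y.~Qiu, Cluster exchange groupoids and framed quadratic differentials, Invent. Math. 220 (2020).
\bibitem[KZ1]{KZ1} M.~Kontsevich, A.~Zorich, Lyapunov exponents and Hodge theory, arXiv:hep-th/9701164.
\bibitem[KZ2]{KZ2} M.~Kontsevich, A.~Zorich, Connected components of the moduli spaces of Abelian differentials with prescribed singularities, Invent. Math. 153 (2003).
\bibitem[LL]{LL} A.~Landesman, I.~Levy, Homological stability for Hurwitz spaces and applications, preprint (2025).
\bibitem[La]{La} E.~Lanneau, Parity of the spin structure defined by a quadratic differential, arXiv:math/0210116.
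\bibitem[LM]{LM} E.~Looijenga, G.~Mondello, The fine structure of the moduli space of abelian differentials in genus 3, Geom. Dedicata 169 (2014).
\bibitem[MS]{MS} H.~Masur, J.~Smillie, Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms, Comment. Math. Helv. 68 (1993).
\bibitem[Mo]{Mo} G.~Mondello, On the cohomological dimension of the moduli space of Riemann surfaces, arXiv:1405.2608.
\bibitem[Pu]{Pu} A.~Putman, Partial Torelli groups and homological stability, arXiv:1901.06624.
\bibitem[Sa]{Sa} N.~Salter, Fundamental groups of strata of abelian differentials of low codimension, arXiv:2509.25357.
\bibitem[To]{To} P.~Tosteson, Stable homology of strata of abelian differentials, arXiv:2603.24563.
\end{thebibliography}

\end{document}
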